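\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\step}[1]{\medskip\noindent\underline{Step #1:}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[The decay threshold for ac spectrum in two dimensions]{The decay threshold for the AC spectrum of two-dimensional random Schr\"odinger operators with Cauchy potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

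\begin{abstract}
We study the discrete Schr\"odinger operator on $\Z^2$ with independent Cauchy distributed potentials of width $(\log|x|)^{-\beta}$. For $\beta>1$ we prove that almost surely the spectrum fills $(-4,4)$ and is purely absolutely continuous (ac) there. For $\beta\le1$ there is almost surely no ac spectrum. This is a two-dimensional counterpart of the threshold found by Delyon, Simon, and Souillard on the line. Bourgain's theorems on $\Z^2$, for Bernoulli and Gaussian variables, require decay by a power of $|x|$.
\end{abstract}

\maketitle

\section{Model and Statement of Results}

This paper asks how slowly a random potential on $\Z^2$ can decay without destroying the absolutely continuous (ac) spectrum. We determine the critical rate for the Cauchy distribution.

We write $|x|$ for the maximum norm and $B(z,r)$ for the square $\{x:|x-z|\le r\}$. Let $(\omega_x)_{x\in\Z^2}$ be independent with density $\pi^{-1}(1+\omega^2)^{-1}$. For $\gamma_0>0$ and $\beta\ge0$ put
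\[
V_x:=\gamma(x)\,\omega_x,\qquad \gamma(x):=\gamma_0\,\big(\log(2+|x|)\big)^{-\beta}.
\]
On $\ell^2(\Z^2)$ let $H:=\Delta+V$, where $(\Delta\varphi)(x):=-\sum_{y\sim x}\varphi(y)$. It is self-adjoint on the domain of $V$, and $\sigma(\Delta)=[-4,4]$.

\begin{theorem}\label{thm:ac}
Let $\beta>1$. Then, with probability one, $[-4,4]\subseteq\sigma_{\rm ac}(H)$ and the singular part of $H$ gives no weight to $(-4,4)$.
\end{theorem}

The second result is much easier. It shows that the exponent cannot be lowered.

\begin{theorem}\label{thm:sing}
Let $0\le\beta\le1$. Then, with probability one, $\sigma_{\rm ac}(H)=\emptyset$.
\end{theorem}

\medskip\noindent{\bf Remarks:}
On the line the threshold is summability of the variances \cite{DSS}. Froese, Hasler, and Spitzer \cite{FHS} showed that this condition gives ac spectrum on strips; see also \cite{GS}. On $\Z^2$, Bourgain \cite{B02,B03} obtained ac spectrum for Bernoulli and Gaussian potentials with envelope $|x|^{-\alpha}$, first for $\alpha>1/2$ and then for $\alpha>1/3$. We know of no earlier result on $\Z^2$ that allows logarithmic decay or locates a threshold. The deterministic $L^2$ conjecture discussed in \cite{FHS} has been disproved \cite{BY}.

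For non-decaying, uniformly distributed potentials, recent preprints of OpenAI establish an interval of ac spectrum at weak disorder in dimensions $d\ge3$ \cite{O1} and pure point spectrum for $d=2$ \cite{O2}. Delocalization on finite scales is treated in \cite{BDH,LY,YY}, and the Cauchy model in \cite{Ll,Sa}.

The width $\gamma$ is a scattering rate, and so plays the part of a variance. The two theorems say that there is ac spectrum exactly when $\sum_x\gamma(x)(1+|x|)^{-2}<\infty$, that is, when the resistor network with conductances $1/\gamma(x)$ is transient. On a strip, transience is the summability condition of \cite{FHS}. For bounded centered variables one therefore expects the critical envelope $(\log|x|)^{-1/2}$. We do not prove this, because we use the mean value property of the Cauchy law throughout.

\medskip\noindent{\bf Example.}
For $\beta=2$, a fraction of order $(\log r)^{-2}$ of the sites in $B(0,r)$ have $|V_x|>1$. A straight ray meets infinitely many such sites, and the ac spectrum survives nonetheless.

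\medskip\noindent{\bf Remarks:}
As in \cite{FHS}, we keep a Green's function away from the real axis by summing second order errors. Here the sum runs over length scales. Several tools are borrowed. Absorbing leads viewed as nodes of a resistor network go back to B\"uttiker \cite{Bu}. The energy identity in Lemma \ref{lem:basic}(b), its use with Cauchy variables, and Lemma \ref{lem:basic}(d) appear in \cite{O2}. Two devices come from \cite{O1} (see also \cite{YY}): bounding fourth moments of rows through the inverse of the network Laplacian, and removing a bad region after making regularized projection weights small. Elimination in random order as a matrix martingale is due to Kyng and Sachdeva \cite{KS}. The induction follows the pattern of multiscale analysis \cite{FS}. What is specific to our problem is that the conductance does not grow with the scale. To reach $\beta=1$ we must show that each scale costs only a fraction $\gamma^{1-o(1)}$ of it.

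\section{Proofs of Theorems \ref{thm:ac} and \ref{thm:sing}}

Attach to each site an independent planar Brownian motion started at $-i\gamma(x)$, and realize $V_x$ as the point where it first meets $\R$. Fix $E\in\R$ and a finite square $\BB$. A \emph{state} arises by running these motions one at a time, selecting and stopping them on the basis of what has been seen. Let $Z_x$ be the current position and $\eta_x:=-\im Z_x$. The sites in $A:=\{x:\eta_x>0\}$ are called \emph{leads}. A lead is \emph{fresh} if it has not moved. To \emph{close} it is to run its motion until $Z_x=V_x$. Put
\[
G:=(\Delta_\BB+Z-E)^{-1},\qquad S:=1+2i\,\eta^{1/2}G\eta^{1/2}\quad\text{on }\ell^2(A).
\]
The inverse exists almost surely, since a null vector would vanish on $A$ and be an eigenvector of $H_\BB$. By the identity $\im G=G^*\eta G$, the symmetric matrix $S$ is unitary. We set $P_{xy}:=|S_{xy}|^2$ for $x\ne y$, $P_{xx}:=0$, and
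\[
T_x:=\sum_yP_{xy}=1-|S_{xx}|^2,\qquad
\cE_W(u):=\frac12\sum_{x,y\in A\cap W}P_{xy}(u_x-u_y)^2,\qquad\cE:=\cE_\BB,
\]
for real $u$. Sums of $P_{xy}$ over sets are written $P(x,W)$ and $P(U,W)$.

By the resolvent identity, closing a set $F$ of leads produces
\begin{equation}\label{eq:close}
S'=S_{F^cF^c}+S_{F^cF}(1-\theta S_{FF})^{-1}\theta\,S_{FF^c},
\end{equation}
where $\theta$ is diagonal with independent entries, uniform on the unit circle. For $F=\{w\}$ this reads $S'=S+\zeta\phi\phi^T$, with the unit vector $\phi=\phi^w:=T_w^{-1/2}(S_{xw})_{x\ne w}$ and
\begin{equation}\label{eq:zeta}
\zeta=\frac{T_w\theta}{1-\theta S_{ww}},\qquad|\zeta|\le2,\quad\E\zeta=\E\zeta^2=0,\quad\E|\zeta|^2=T_w.
\end{equation}
In particular $\E P'_{xy}=P_{xy}+P_{xw}P_{wy}/T_w$ for $x\ne y$. Let $\Var_w(u)$ be the variance of $u$ with respect to the weights $|\phi_x|^2$.

\begin{lemma}\label{lem:basic}
(a) Suppose that only leads in $W$ move, and let $x,y\notin W$. Then $S_{xy}$ is a martingale, $\|(S_{xy})_{y\in Y}\|^{1/2}$ is a submartingale for $Y\subseteq W^c$, and $P(x,W)$ is a supermartingale. Moreover $\E\sum_{y\notin W}|S'_{xy}-S_{xy}|^2\le P(x,W)$.

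(b) For fixed $u$, $\cE(u)$ is a supermartingale. When $w$ is closed,
\[
\cE'(u)=\min_{u_w}\cE(u)+M_w(u),
\]
where $M_w$ is a quadratic form with $\E M_w=0$ and $|M_w|\le2|\zeta|\Var_w$.

(c) If all leads are fresh, then $\cE(f)\le C\sum_x\gamma(x)^{-1}\im G_{xx}\sum_{y\sim x}(f_x-f_y)^2$.

(d) If $B$ is a contraction and $\theta$ is as in \eqref{eq:close}, then for all matrices $U_1,U_2$
\[
\PP\big(\|U_1(1-\theta B)^{-1}\theta U_2\|_{\rm HS}>a\|U_1\|_{\rm HS}\|U_2\|_{\rm HS}\big)\le C/a .
\]
\end{lemma}

\begin{proof}
(a) These entries are bounded holomorphic functions of $(Z_w)_{w\in W}$, and rows of $S$ have norm one.

(b) Moving $Z_w$ changes $S$ on $A\setminus\{w\}$ by $\zeta\phi\phi^T$, with $\zeta$ bounded and holomorphic in $Z_w$. Subtract a constant so that $u_w=0$. Then $\cE(u)={\rm tr}(u^2-uSuS^*)$ changes by $-2\re(\zeta\,\phi^TuS^*u\phi)-|\zeta|^2(\phi^*u\phi)^2$. The last term vanishes for the minimizing $u_w$.

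(c) We have $\cE(f)=2\|\eta^{1/2}G[\Delta,f]G\eta^{1/2}\|_{\rm HS}^2$. Use $\|\eta^{1/2}G\eta^{1/2}\|\le1$ and $G\eta G^*=\im G$.

(d) Replace $\theta$ by $z\theta$ and average over $|z|=1$. The function $2(1-z\theta B)^{-1}-1$ is the Herglotz integral of a positive matrix measure $\mu$ of mass $1$. The variation of $U_1\mu\,\theta U_2$ in Hilbert--Schmidt norm is at most $\|U_1\|_{\rm HS}\|U_2\|_{\rm HS}$. Now apply the weak type $(1,1)$ inequality for conjugate functions with values in a Hilbert space; cf.\ \cite[Lemma 3.1]{AENSS} and \cite{O2}.
\end{proof}

Let $o$ be a site and $Z_o$ a non-real stopped position of its motion, both determined by the motions in some finite square. Let $s:=1+2i\eta_o\,G_{oo}$, with $G$ the boundary value at $E+i0$ of the resolvent on $\Z^2$ in which $V_o$ is replaced by $Z_o$. For almost every $E$ it exists almost surely. Then $|s|\le1$, and $|s|<1$ if and only if $(H-E-i0)^{-1}_{oo}$ has positive imaginary part. Let $s_r$ be the conditional expectation of $s$ given the motions in $B(0,r)$, and put
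\[
\cT(r):=\E\big[1-|s_r|^2\big],\qquad\text{so that}\quad\cT(r)\downarrow\E\big[1-|s|^2\big].
\]
By the mean value property, $s_r$ is obtained by closing $B(0,r)\setminus\{o\}$ and leaving the exterior fresh. In the exterior the wave $G\delta_o$ decays at rate $c\gamma$, uniformly in the imaginary part of the energy, by the Combes--Thomas argument. So for large $r$ we may compute $s_r$ in any square $\BB\supseteq B(0,r^2)$, with an error below $e^{-r}$. Put
\[
g=g(r):=(\log r)^\beta,\qquad v=v(r):=(\log g)^{-6}.
\]

\begin{theorem}\label{thm:loss}
Let $\beta>1$ and let $J\subset(-4,4)\setminus\{0\}$ be compact. Take $r_0$ large, and replace $\gamma$ by $\min\{\gamma,\gamma((r_0,0))\}$. Then $o$ and $Z_o$ can be chosen so that for almost all $E\in J$
\[
\cT(r_0)\ge c\,v(r_0),\qquad\cT(r)-\cT(r^2)\le C\,v(r)^2\quad(r\ge r_0).
\]
The constants $c,C>0$ do not depend on $r_0$.
\end{theorem}

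\noindent{\it Proof of Theorem \ref{thm:ac}.}

\step1 Almost surely, $(-4,4)$ lies in an essential support of the ac spectrum.

\medskip
Changing finitely many $V_x$ does not affect this support. By Kolmogorov's zero-one law it is therefore deterministic up to null sets, and we may modify $\gamma$ as in Theorem \ref{thm:loss}. Along $r_k=r_0^{2^k}$ we have $v(r_k)\asymp(k+k_0)^{-6}$, where $k_0=\log\log r_0$. Hence $\E[1-|s|^2]\ge ck_0^{-6}-Ck_0^{-11}>0$ for almost every $E\in J$, and the claim follows by Fubini's theorem.

\step2 There is no singular spectrum in $(-4,4)$.

\medskip
By \cite{JL}, the spectral measures $\mu_x$ of the vectors $\delta_x$ are almost surely equivalent. So for each $x$, the set of $E$ at which $(H-E-i0)^{-1}_{xx}$ is finite and non-real has full measure in $(-4,4)$. This set carries no singular part of $\mu_x$ and does not depend on $V_x$. By spectral averaging over $V_x$, its complement in $(-4,4)$ almost surely has $\mu_x$-measure zero.\qed

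\medskip\noindent{\it Proof of Theorem \ref{thm:sing}.}
Let $o$ be any site, with its lead fresh. Let $f$ equal $1$ at $o$ and vanish outside $B(0,r)$. After $B(0,r)\setminus\{o\}$ is closed we have $T_o=\cE(f)$. Apply Lemma \ref{lem:basic}(b) and (c), integrate using $\int\im G_{xx}\,dE\le\pi$, and let $\BB\uparrow\Z^2$. This gives
\[
\int\cT(r)\,dE\le C\sum_x\gamma(x)^{-1}\sum_{y\sim x}(f_x-f_y)^2 .
\]
Let $f$ drop across the $k$-th dyadic annulus by an amount proportional to $k^{-\beta}$. The right side is then $O\big((\sum_{k\le\log_2r}k^{-\beta})^{-1}\big)$, which tends to zero. Hence almost surely $|s|=1$ for almost every $E$, and $\mu_o$ is singular.\qed

\bigskip
It remains to prove Theorem \ref{thm:loss}. Fix $r\ge r_0$ and $\BB=B(0,r^5)$. Outside $B(0,\sqrt r)$ we have $\gamma\asymp1/g$. Set
\[
\Omega:=e^{\sqrt{\log g}},\qquad m:=e^{-\log^2g},\qquad R:=\Omega\sqrt g,\qquad L:=g^5,\qquad\rho:=g^{100}.
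\]
Let $K$ be an odd integer of size $g^{C_1}$. The constant $C_1$ is chosen last, and exponents in expressions $g^C$ do not depend on it. The letter $\Lambda$ stands for a power of $\log g$. Its exponent may change from line to line but never depends on the level of the induction. Note that $\Lambda\ll\Omega^c$ and $\Omega^C=g^{o(1)}$. A quantity is \emph{negligible} if it is $O(m^c)$, and \emph{w.o.p.} means outside an event of negligible probability.

Let $\cW$ be the event that $|V_x|,|Z_x|\le e^g$ along all motions in $\BB$, and $\|(H_Q-E)^{-1}\|\le e^g$ for all squares $Q\subseteq\BB$. Since $\log r=g^{1/\beta}$, Wegner's estimate gives $\PP(\cW^c)\le e^{-g/2}$. Deterministic comparisons of Green's functions are made on $\cW$. In conditional estimates we discard the pasts for which $\cW^c$ has conditional probability above $e^{-g/4}$.

A site $x$ is \emph{screened at distance $d$} if some $\psi$ supported in $B(x,d)$ satisfies $\|(\Delta+Z-E)\psi-\delta_x\|_1\le e^{-g^2}$. By Lemma \ref{lem:screen} below, $G\delta_x$ is then practically independent of the distant part of the state.

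We now close the leads in levels. At \emph{level $0$} we stop each motion when it leaves the strip $-v<\im z<0$. We then close every lead that has another lead within distance $g^{1/10}$. At \emph{level $j\ge1$} we tile the plane by \emph{cells} of side $K^j$ centered at $K^j\Z^2$, and measure lengths in units of $K^j$. There will be at most one lead in each cell. For $u$ defined on the leads, let $\hat u(z)$ be its average with weights proportional to $\chi((z-x)/\sqrt g)$, where $\chi\ge0$ is a fixed smooth bump.

The cell with center $z_0$ is \emph{regular} if the following hold in $B(z_0,2L)$, with $S$ computed in the square $B(z_0,3L)$ instead of $\BB$.
\begin{itemize}
\item[(R1)] Every cell contains a lead, and every site is screened at distance $g^4$.
\item[(R2)] $T_x\ge v^2$, $P_{xy}\le\Omega/g$ and $P(x,B(x,R)^c)\le m$.
\item[(R3)] $\min_c\sum_{x\in B(z,R)}(u_x-c)^2\le\Omega^3\,\cE_{B(z,3R)}(u)$ for all $z$ and $u$.
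\end{itemize}
For $z$ in a regular cell let $U=B(z,L/2)$, and let $\partial U$ be the $10R$-neighborhood of its boundary. Define the resistance $\nu_i(z)$, $i=1,2$, as the least constant such that for all $u$
\begin{equation}\label{eq:nu}
\Big(\int_U\partial_i\hat u\Big)^2\le\nu_i(z)\,|U|\,\big(\cE_U(u)+g\,\cE_{\partial U}(u)\big).
\end{equation}
Let $q(z):=|U|^{-1}\sum_{x,y\in U}P_{xy}|x-y|^2$, and let $T(z)$ be the value of $T_x$ for the lead of the cell. In irregular cells these quantities are set to zero. Always $\nu_i\le\Omega^C/g$ and $q\le\Omega^Cg$.

To pass to level $j+1$, we choose a \emph{survivor} in the central half of each new cell and close all other leads. For $j=0$ we take the lead nearest to the center. For $j\ge1$ we take, among the leads farther than $\rho$ from all irregular cells, one with the largest $T(z)$. If there is no candidate, the cell stays empty. The quantities attached to a point of level $j$ depend only on the motions within distance $4L$ of it.

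The passage needs less than regularity. A state of level $j$, possibly with some more leads closed, is \emph{admissible} on a square $W$ if the following hold there.
\begin{itemize}
\item[(A1)] $T_x\ge v^2/2$, $P_{xy}\le\Omega^C/g$, and $P(x,B(x,\rho)^c)$ is negligible. All sites outside one square of radius $\rho$ are screened at distance $g^6$.
\item[(A2)] With $\Theta=\Omega^C$, for all $\mu$ and $u$ supported in $W$,
\begin{equation}\label{eq:nash}
\langle\mu,u\rangle^2\le\Theta\,\big(\|\mu\|_2^2+\|\mu\|_1^2/g\big)\,\cE(u).
\end{equation}
\item[(A3)] There is a linear smoothing $u\mapsto\bar u$, with $\bar u(z)$ a convex combination of values of $u$ in $B(z,2\rho)$, such that
\[
g\rho^2|\nabla\bar u(z)|^2\le\Lambda\,\cE_{B(z,4\rho)}(u),\qquad\osc_{B(z,2\rho)}(u)^2\le g^C\cE_{B(z,4\rho)}(u).
\]
\item[(A4)] $\sum_{x\in B(z,\rho)}\sum_{|y-x|\le\rho}P_{xy}|x-y|^2\le\Lambda g\rho^2$.
\end{itemize}
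At level $0$ we require $\Theta=\Lambda$, and the bound on $P_{xy}$ in (A1) is replaced by
\begin{itemize}
\item[(A0)] $P_{xy}\le C/|x-y|$, the leads are $g^{1/10}$-separated, and a square of side $d$ contains at most $\Lambda(1+d^2/g)$ of them.
\end{itemize}
For a square $U$, let $U^\pm$ denote $U$ enlarged or shrunk by $K$. For $U=B(z,LK/2)$, let $\nu_i^*(z)$ be the least constant with $(\int_U\partial_i\bar u)^2\le\nu_i^*|U|\,\cE_{U^+}(u)$. By (A3), $\nu_i^*\le\Lambda/g$.

In the next three theorems $z_0$ is the center of a new cell, and $W:=B(z_0,50LK)$ in the old units. They are proved in Appendices B, C and D.

\begin{theorem}\label{thm:step}
Let the state be admissible on $W$. Suppose that each new cell in $W$ has one survivor in its central half, with $T_x\ge2v^2$. Put $\epsilon^2=\Omega^{-1/3}$ at level $0$ and $\epsilon^2=\Omega^C/g$ otherwise. Close all leads but the survivors. Then, with conditional probability at least $1-K^{-90}$, the new cell at $z_0$ is regular and its lead satisfies $|S'_{xx}-S_{xx}|\le\epsilon$. For $z$ in this cell, the new $\nu_i(z)$ has conditional expectation at most $(1+\epsilon^2)\nu_i^*(z)+g^{-3}$.
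\end{theorem}

\begin{theorem}\label{thm:repair}
Let $j\ge1$. Suppose that in $B(z_0,60LK)$ all irregular cells lie in one square $F_0$ of radius $200L$. Suppose also that the averages of $\nu_i$ and $q$ over each square of radius $\rho$ there are at most $\Lambda/g$ and $\Lambda g$. Then we can close leads within distance $\rho/2$ of $F_0$ so that w.o.p.\ the state becomes admissible on $W$. One prescribed lead $o\in F_0$ may be left open, and the conclusion then holds provided $T_o\ge v^2$ afterwards.

If there is no irregular cell, nothing is closed, and $\nu_i^*$ is at most $1+2/g$ times an average of $\nu_i$ with deterministic weights.
\end{theorem}

\begin{theorem}\label{thm:start}
Let $W$ be at distance at least $LK$ from $B(0,\sqrt r)$ and from the boundary of $\BB$. With probability at least $1-K^{-90}$ the state of level $0$ is admissible on $W$, its leads there have $T_x\ge cv$, and every square of side $g$ in $W$ contains one. If $r=r_0$, then $B(0,\sqrt r)$ need not be avoided.
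\end{theorem}

\noindent{\it Proof of Theorem \ref{thm:loss}.}

\step1 Let $1\le j$ and $K^j\le r^3$. At points of level $j$ farther than $100L$ from $B(0,\sqrt r)$ and from the boundary of $\BB$,
\[
\PP(\text{irregular})\le K^{-50},\qquad\E\,\nu_i\le\Big(1+\frac{\Omega^C}g\Big)^j\frac\Lambda g,\qquad\E\,T\ge cv-\frac{j\,\Omega^C}g .
\]
If $r=r_0$, then $B(0,\sqrt r)$ again need not be avoided.

\medskip
For $j=1$ this follows from Theorems \ref{thm:start} and \ref{thm:step}. Assume it for $j$. Since $j\le C\log r=Cg^{1/\beta}$ and $\beta>1$, we have $j\Omega^C/g\le g^{-c}$. This is the only place where the size of $\beta$ matters in the induction. In particular $\E\nu_i\le2\Lambda/g$, with the $\Lambda$ of level one. Also $\E q\le Cg$. To see this, apply Lemma \ref{lem:basic}(b) and (c) to cut-off coordinate functions, noting that $\im G_{xx}\le C$ in the fresh state (Appendix D).

The window $B(z_0,60LK)$ has fewer than $K^3$ cells. The probability that it contains two irregular cells more than $10L$ apart is at most $K^6K^{-100}$. By Hoeffding's inequality for finitely dependent variables, w.o.p.\ the averages required in Theorem \ref{thm:repair} are in order. Likewise, if there is only one group of irregular cells, each survivor w.o.p.\ has $T_x\ge cv-j\Omega^C/g-1/g$, since a maximum is at least an average.

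The leads closed in Theorem \ref{thm:repair} are not survivors, so we may close them first. Theorems \ref{thm:repair} and \ref{thm:step} now give the first claim for $j+1$. With probability $1-K^{-47}$ the window has no irregular cell. On this event Theorem \ref{thm:step} gives the bound for $\E\nu_i$, and it gives the bound for $\E T$ because $\E[T_x-T'_x]=\E|S'_{xx}-S_{xx}|^2$. The complementary event contributes less than $g^{-2}$.

\step2 $\cT(r_0)\ge cv(r_0)$.

\medskip
Take $r=r_0$. Let $o$ be the level one lead of the cell at the origin, with its value $Z_o$. (If there is none, take the fresh lead at the origin.) From then on let $o$ be the survivor of the central cell. As long as the central window is regular and $T_o\ge2v^2$, each level lowers $\E T_o$ by at most $\Omega^C/g$, by Theorem \ref{thm:step}. The choice of $o$ affects Step 1 only within distance $100L$ of the origin, where regularity is supplied by the same theorem. Continue up to the first level with $K^j>4r^2$. By Step 1, all these windows are regular, except with probability $K^{-40}$, as long as $T_o\ge2v^2$. So the total loss in $\E T_o$ is at most $Cv^2$.

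At the last level $B(0,r^2)\setminus\{o\}$ is closed. Since further closing can only lower $\E T_o$, we get $\cT(r^2)\ge\E T_o-e^{-r}$. Thus $\cT(r_0)\ge\cT(r_0^2)\ge cv$.

\step3 $\cT(r)-\cT(r^2)\le Cv(r)^2$.

\medskip
Keep $o$ and $Z_o$ from Step 2. Close the rest of $B(0,\sqrt r)$ at the outset, and always let $o$ be the survivor of its cell. Let $j_0$ be the first level with $K^{j_0}\ge\sqrt r$. Except with probability $K^{-40}$, all irregular cells near the origin then lie in $F_0=B(0,200L)$. Apply Theorem \ref{thm:repair}, leaving $o$ open, and let $T^*$ be the resulting value of $T_o$. From here on we argue as in Step 2, stopping if $T_o<2v^2$. This yields $\cT(r^2)\ge\E T^*-Cv^2$.

Let $s'$ be the value of $S_{oo}$ after all leads of $B(0,\rho)$ except $o$ have been closed as well. Then $\E T^*\ge1-\E|s'|^2$. The surrounding sites are screened, so $s'$ is within $K^{-1}$ in $L^2$ of a function of the motions in the square of $2\rho K^{j_0}<r$ sites. As $s'$ is a conditional expectation of $s$, up to $e^{-r}$, it follows that $\E|s'|^2\le\E|s_r|^2+CK^{-1}$. Hence $\E T^*\ge\cT(r)-CK^{-1}$.\qed

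\section*{Appendix A: Two estimates}

\begin{lemma}\label{lem:screen}
On $\cW$, in any square and any state with $\eta\ge c/g$ on the leads, $\|G\|\le e^{5g}$. If $x$ is screened by $\psi$, then $\|G\delta_x-\psi\|\le e^{-g^2/2}$.

Suppose that all sites within $20d$ of a square contour are screened at distance $d$, and that $x$ is farther than $20d$ from the contour. Then $G\delta_x$ is at most $e^{-9g^2}$ on the other side. It changes by at most $e^{-9g^2}$ if the state is altered on that side.
\end{lemma}

\begin{proof}
If $(\Delta+Z-E)\psi=f$, then $\|\psi\|\le e^g(\|f\|+2e^g\|1_A\psi\|)$ and $\|1_A\psi\|^2\le Cg\|f\|\|\psi\|$. This gives the first two claims. Correcting the error in the definition of screening repeatedly, we obtain near the contour approximate solutions of range $11(d+1)$ with error $e^{-11g^2}$. By the symmetry of $G$, the wave $G\delta_x$ is at most $e^{-10g^2}$ next to the contour. Cut it off there and use the bound on $G$.
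\end{proof}

Let $\cC\subseteq D\subseteq A$ with $|D|\le K^3$. To close $\cC$ \emph{in random order}, we repeatedly pick a uniform element of $\cC$ and close it if it is still open. Each pick takes time $1/|\cC|$. W.o.p.\ this is finished by time $\log^2g$, and the final state does not depend on the order. Let $\cC_t$ be the part of $\cC$ open at time $t$. A superscript $0$ marks initial values. Let $M$ be the sum of the forms $M_w$ so far, acting on functions supported in $D$. By Lemma \ref{lem:basic}(b),
\begin{equation}\label{eq:schur}
\cE(u)=\min\big\{\cE^0(\tilde u)+M(\tilde u):\tilde u\text{ extends }u\big\}.
\end{equation}
On the open part of $D$ put $X:=(T-P)^{-1}$, with $T$ diagonal. Then $X(\mu):=\langle\mu,X\mu\rangle=\sup_u\langle\mu,u\rangle^2/\cE(u)$, and
\begin{equation}\label{eq:X}
X(Tf)=\langle f,Tf\rangle+\langle f,Pf\rangle+X(Pf).
\end{equation}
We use Freedman's inequality \cite{Tr}. If a martingale of Hermitian $n\times n$ matrices has increments of norm at most $a$ and predictable quadratic variation of norm at most $\sigma^2$, then its norm ever exceeds $C(\sigma\log g+a\log^2g)$ with probability at most $2nm$.

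\begin{lemma}\label{lem:order}
Assume $T_x\ge v^3$ and \eqref{eq:nash} on $D$, and $P_{xy}\le\kappa+N_{xy}$ for $x\in D$, $y\in\cC$. Here $\kappa\ge1/g$, and $N\ge0$ is symmetric, has row sums at most $\delta$, and satisfies $(N^2)_{xy}\le\delta(\kappa+N_{xy})$ for $x\ne y$. Suppose that $\kappa_*:=\Lambda\Theta\kappa\le\delta$, for a suitable $\Lambda$, and $\Theta\delta\le\Omega^{-1/3}$. Close $\cC$ in random order. Then w.o.p., at all times and for all open $x\ne y$ in $D$,
\begin{equation}\label{eq:order}
|M|\le\Lambda\sqrt{\Theta\delta}\;\cE^0,\qquad|S_{xx}-S^0_{xx}|^2\le\Lambda\delta,\qquad|S_{xy}-S^0_{xy}|^2\le\kappa_*+N_{xy}.
\end{equation}
Suppose in addition that $N=0$, $\delta\le g^{-1/2}$, and that for $\mu$ supported in $\cC_{t_1}$
\begin{equation}\label{eq:sharp}
X^0(\mu)\le(1+o(1))\sum\mu_x^2/T^0_x+\kappa_1\|\mu\|_1^2,\qquad\kappa_1\ge1/g .
\end{equation}
Then w.o.p.\ each $S_{xy}$, $x\ne y$, moves by at most $\Lambda\sqrt{\kappa_1}$ after time $t_1+2\log g$.
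\end{lemma}

\begin{proof}
Stop at the first violation of \eqref{eq:order}. We show that w.o.p.\ it does not occur. Until then $T=(1+o(1))T^0$, and $P_{xy}\le4\kappa_*+4N_{xy}$ for $y\in\cC_t$. Call $y$ \emph{near} $x$ if $N_{xy}\ge\kappa_*$, and \emph{far} otherwise.

\step1 The form $M$.

\medskip
By \eqref{eq:nash} and duality,
\begin{equation}\label{eq:lev}
\Var_w(u)\le\sum_y|\phi_y|^2u_y^2\le\Lambda\Theta\delta\,\cE^0(u).
\end{equation}
Also $\sum_wT_w\Var_w\le2\cE\le4\cE^0$. We may write $M_w=B^*K_wB$ with $B^*B=\Var_w$ and $\|K_w\|\le2|\zeta|$. So, in a basis orthonormal for $\cE^0$, the martingale $M$ has increments at most $\Lambda\Theta\delta$ and quadratic variation at most $\Lambda\Theta\delta$ per unit time. Freedman's inequality gives the first bound.

\step2 The fourth moments $I_x:=\sum_{y\in\cC_t\text{ far}}P_{xy}^2/T_y^0$.

\medskip
For $f$ supported in $\cC$ we have $\|P^0f\|_2^2\le2\delta^2\|f\|_2^2+2\kappa\|f\|_1^2$. So \eqref{eq:X} and \eqref{eq:nash} give \eqref{eq:sharp} on all of $\cC$, with $\kappa_1=\Lambda\Theta\kappa$. We choose $\kappa_*$ to be $\log^6g$ times this number. By \eqref{eq:schur} we have $X\le(1+o(1))X^0$. Using \eqref{eq:X} once more,
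\begin{equation}\label{eq:mix}
\langle f,Pf\rangle\le o(1)\langle f,Tf\rangle+2\kappa_1\|Tf\|_1^2\qquad\text{for $f$ supported in }\cC_t .
\end{equation}
By \eqref{eq:zeta}, $\E|a+\zeta b|^4\le|a|^4+T_w|b|^2(5|a|^2+20|b|^2)$. We apply this with $b=\phi_x\phi_y$, so that $|b|^2\le\Lambda\delta\kappa_*$ for far $y$. Let $f_y=P_{xy}/T_y$ on the far part of $\cC_t$. The drift of $I_x$ per unit time is at most
\[
-(1-o(1))I_x+6\langle f,Pf\rangle+\Lambda\delta\kappa_*\le-\tfrac12I_x+12\kappa_1+\Lambda\delta\kappa_* .
\]
The first term comes from the removal of $w$, and the last also covers near $w$.

The increment of $I_x$ is at most $C|\phi_x|\,|\langle\phi^w,a\rangle|+\Lambda\kappa_*P_{xw}$ in size, where $a_y=P_{xy}S_{xy}/T^0_y$ on the far part and $\|a\|^2\le\Lambda\kappa_*^2$. By unitarity, $\sum_w|\langle\phi^w,a\rangle|^2\le\Lambda\|a\|^2$. As $P_{xw}\le C\delta$, the martingale part of $I_x$ is w.o.p.\ at most $\Lambda\sqrt\delta\,\kappa_*$. Hence, for $t\ge t'$,
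\begin{equation}\label{eq:I}
I_x(t)\le e^{-(t-t')/2}I_x(t')+C\kappa_1+\Lambda\sqrt\delta\,\kappa_* .
\end{equation}

\step3 The entries.

\medskip
The martingale $S_{xy}$ has quadratic variation $\sum_{w\in\cC_t}P_{xw}P_{wy}/T_w$ per unit time. For $x\ne y$ this is at most $2\sqrt{I_xI_y}+\Lambda\delta(\kappa_*+N_{xy})$, and the last term also bounds the squared increments. For $x=y$ both are at most $\Lambda\delta$. Freedman's inequality and \eqref{eq:I} complete the proof of \eqref{eq:order}. For the last assertion use \eqref{eq:mix} and \eqref{eq:I} from $t'=t_1$ on, with the given $\kappa_1$.
\end{proof}

\section*{Appendix B: Proof of Theorem \ref{thm:step}}

Lengths are in the old units. Let $D$ be the set of leads in $B(z_0,45LK)$ and $A'$ the set of survivors. Lemma \ref{lem:order} applies to every $\cC\subseteq D$, with $N=0$ and $\delta=\Omega^C/g$. At level $0$ we take instead $N_{xy}=C/|x-y|$ for $|x-y|\le g/\sqrt\Omega$, and zero otherwise. Then $\kappa=C\sqrt\Omega/g$ and $\delta=\Lambda/\sqrt\Omega$. In both cases $\Lambda|M|\le\epsilon\,\cE^0$ w.o.p., for any fixed $\Lambda$.

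\step1 Extension of functions.

\medskip
Put $\cD_U(f):=\int_U\sup_{B(z,4\rho)}|\nabla f|^2dz$. By (A4), $\cE^0(f)\le\Lambda g\,\cD(f)$, up to a negligible multiple of $\|f\|_\infty^2$. By (A3), $g\,\cD_U(\bar u)\le\Lambda\cE^0_{U^+}(u)$.

Let $U$ be a square of side between $K$ and $10LK$, and let $c$ be the mean of $\bar u$ on it. Extend $\bar u-c$ by reflection and a cutoff to a function $f$ supported in the fivefold square. Let $\chi=1$ on $U$ be a cutoff with gradient $C/K$. The function $u^{\rm ext}:=f+\chi(u-\bar u)$ is linear in $u$ and, by (A3),
\begin{equation}\label{eq:ext}
u^{\rm ext}=u-c\ \text{ on }U,\qquad\cE^0(u^{\rm ext})\le\Lambda\,\cE^0_{U^+}(u).
\end{equation}
We have $X^0_{xx}\le\Lambda$ by \eqref{eq:sharp}, and effective resistances in a planar grid are logarithmic. Therefore
\begin{equation}\label{eq:osc}
\osc_U(u)^2+g\,\osc_U(\bar u)^2\le\Lambda\,\cE^0_{U^+}(u).
\end{equation}
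Testing with cut-off coordinate functions shows that, initially and whenever $|M|\le\cE^0$,
\begin{equation}\label{eq:second}
\sum_{x,y\in U}P_{xy}|x-y|^2\le\Lambda g|U| .
\end{equation}

\step2 There is $\xi_0=\Lambda\sqrt g\,K$ with the following property. Let $\cC$ be the set of non-survivors in a ring $B(z,a+\xi_0)\setminus B(z,a)$, where $a\le\xi_0\log^3g$. Let $\tau$ be the value of $P(\text{inside},\text{outside})$ after $\cC$ is closed. Then $\E\tau\le g^{-1/5}$.

\medskip
First let $j\ge1$. By \eqref{eq:osc} and \eqref{eq:second}, every $\varphi$ that vanishes on $A'$ satisfies
\[
\sum_x\varphi_x^2\sum_{|y-x|\le K}P_{xy}|x-y|^2\le\Lambda gK^2\cE^0(\varphi).
\]
Let $h$ be the probability that the walk with conductances $P$ leaves $B(x,\xi_0/10)$ before it hits $A'$. Take $\log^2g$ nested cutoffs $\chi_i$ around $x$ with gradient $C\log^2g/\xi_0$. Up to negligible terms,
\[
\cE^0(\chi_ih)=\tfrac12\sum P_{yy'}h_yh_{y'}\big(\chi_i(y)-\chi_i(y')\big)^2\le\tfrac14\cE^0(\chi_{i-1}h).
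\]
So $h(x)$ is negligible. Consequently, eliminating any part of $\cC$ from $\cE^0$ by minimization creates only negligible conductances of length above $\xi_0/10$.

Let $u_1$ be the indicator of the inside. Let $u_2$ be a smooth cutoff on the outside, equal to $1$ within distance $\xi_0$ of the ring. Both vanish on the survivors in the ring. Let $h_1,h_2$ be their $\cE^0$-harmonic extensions to $\cC$. As there are only $\Lambda g$ survivors nearby, $\cE^0(h_i)\le\Lambda g$. By \eqref{eq:schur}, up to negligible terms,
\[
\tau=-\cE(u_1,u_2)=-M(h_1,h_2)+\big\langle Mh_1,(\cE^0+M)_{\cC\cC}^{-1}Mh_2\big\rangle .
\]
The first term has mean zero. Omitting $M$ from the inverse costs at most $\epsilon^3\Lambda g$. By orthogonality of martingale increments and \eqref{eq:lev}, what remains has mean at most
\[
\epsilon^2\,\E\int\sum_{w\in\cC_t}T_w\Var_w(h_1)^{1/2}\Var_w(h_2)^{1/2}\,dt .
\]
Consider $w$ in the outer half of the ring. The function $h_1$ is negligible outside $B(z,a+\xi_0/5)$. So $\sum T_w\Var_w(h_1)\le-\cE(f_1,f_2)$, up to negligible terms, for smooth cutoffs $f_1,f_2$ whose supports are $\xi_0/10$ apart. By \eqref{eq:schur} and the preceding paragraph, this is at most $\epsilon\Lambda g$. Also $\sum T_w\Var_w(h_2)\le\Lambda g$. The inner half is symmetric. Altogether $\E\tau\le\Lambda g\,\epsilon^{5/2}\le g^{-1/5}$.

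At level $0$ we prepare the ring first. Call two leads \emph{partners} if $N_{xy}>0$. We close, each time in random order,
\begin{itemize}
\item[(i)] the leads of $\cC$ that have a partner outside $\cC$;
\item[(ii)] the rest of $\cC$, but only up to time $4\log g$;
\item[(iii)] the remaining leads of $\cC$ that have an open partner.
\end{itemize}
Lemma \ref{lem:order} applies three times. Afterwards $P_{xy}\le\Omega^C/g$ for all open $y\in\cC$, and $\cE$ is within a factor $2$ of the minimum of $\cE^0$ over extensions. Thus \eqref{eq:nash}, \eqref{eq:second} and the first inequality of this step survive. We claim that, with probability $1-K^{-90}$, the edges longer than $K$ within $D$ have total weight at most $K^{-100}$. The argument above then applies to the prepared state, with errors $K^{-20}$ in place of negligible ones.

Put $k=200$. Closing $w$ adds in the mean at most $2^k\sum_yP_{wy}|w-y|^k$ to the moment $\sum_{x,y\in D}P_{xy}|x-y|^k$. In random order, therefore,
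\begin{equation}\label{eq:mom}
\text{the expected moment grows by at most the factor }e^{2^kt}\text{ in time }t .
\end{equation}
This handles (ii). Let $B$ be the set closed in (i) or (iii), and give its open leads the weight $a_x=2^k$ and all others the weight $1$. The same computation shows that $\sum a_xa_yP_{xy}|x-y|^k$ is a supermartingale as long as $P(w,B)\le2^{-k}T_w$ for all open $w\in B$. So the claim follows from Markov's inequality once this condition is verified.

As in Step 2 of Lemma \ref{lem:order}, a sum $\sum_yP_{xy}n_y$ with weights $n_y\le\Lambda$ has martingale part at most $\Lambda\sqrt\delta$. Since $P(x,B)$ is a supermartingale, it suffices to check that it is at most $\Lambda\sqrt\delta$ initially. For (i) this follows from (A0). For (iii) let $n_y$, for $y\in\cC_t$, be the number of open partners of $y$ during (ii). W.o.p.\ $n_y\le\Lambda$ after time $2\log g$. The quantities $\sigma_x:=\sum_yP_{xy}n_y/T^0_x$ have drift at most $(1+o(1))\max\sigma-2\sigma_x$, because a pair disappears when either member is closed. Hence $\max\sigma\le\Lambda\sqrt\delta$ at time $4\log g$.

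\step3 Put $\xi:=\xi_0\log^3g$. After any fixed set of non-survivors is closed, w.o.p.
\begin{equation}\label{eq:range}
P(x,B(x,\xi)^c)\le m^2\qquad\text{for all leads }x\in B(z_0,20LK).
\end{equation}
After all of them are closed, w.o.p.\ every site of $B(z_0,5LK)$ is screened at distance $g^4K$.

\medskip
Surround $x$ by $\frac13\log^3g$ rings as in Step 2, separated by gaps of width $K$. Each gap contains a contour as in Lemma \ref{lem:screen}. By Lemma \ref{lem:basic}(a) we may assume that all non-survivors other than $x$ are closed up to the last ring, and none beyond it.

Let $t_i$ be the row of $x$, restricted to the outside of ring $i$, when the non-survivors have been closed up to that ring. Next close ring $i+1$. Up to errors $e^{-7g^2}$, this does not change the row, which vanishes beyond the gap. Up to the same error, the block of $S$ from the gap to the outside of ring $i+1$ has Hilbert--Schmidt norm at most $\sqrt{\tau_{i+1}}$. Here $\tau_{i+1}$ is the variable of Step 2, which depends only on the potentials in its own ring. Now close the gap. By \eqref{eq:close} and Lemma \ref{lem:basic}(d), on $\cW$,
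\[
\|t_{i+1}\|\le Y_i\big(\sqrt{\tau_{i+1}}+e^{-7g^2}\big)\|t_i\|+e^{-6g^2},
\]
where $Y_i$ has conditional tail at most $C/a$. Iterate, and take the expectation of the square root of the resulting bound. Each ring contributes a factor $C\,\E\tau^{1/4}\le\frac12$, and Markov's inequality gives \eqref{eq:range}.

By \eqref{eq:range}, every ring of width $2\xi$ in the region has $\E\tau\le g^{-1}$, whatever its radius. Repeat the argument with $g^3$ such rings around an arbitrary site $x$, for the vector $(\sqrt{\eta_y}\,G_{xy})_y$, whose norm is at most $e^{5g}$. Its part beyond the last ring is at most $e^{-3g^2}$, except with probability $e^{-g^2}$ on $\cW$. By Lemma \ref{lem:screen} and the resolvent identity, $G\delta_x$ is then at most $e^{-2g^2}$ on the boundary of $B(x,g^4K)$, also after the outer leads are closed. A union bound over the $e^{o(g)}$ sites gives (R1).

\step4 (R2) holds.

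\medskip
Close the non-survivors of $B(z_0,5LK)$ in random order. By \eqref{eq:range} and Lemma \ref{lem:basic}(a), later closings change the rows in $B(z_0,4LK)$ negligibly, w.o.p. Since $\xi\ll RK$, only the bound on $P_{xy}$ is left. At level $0$, \eqref{eq:order} gives $P_{xy}\le\Lambda\sqrt\Omega/g$, which suffices.

Let $j\ge1$. By \eqref{eq:X}, $X^0_{xy}\le\Omega^C/g$ for $x\ne y$. By (A3), $X^0(h)\le\Lambda/g+g^C\|h\|_2^2$ for probability vectors $h$. Let $h^x$ be the law of the walk from $x$ after a uniformly chosen number of steps less than $n$. Then $\|h^x\|_2^2\le\Lambda/n$. If $|x-y|>2n\rho$, then $X^0_{xy}=\langle h^x,X^0h^y\rangle$, up to a negligible error. With $n=g^C$ we get $X^0_{xy}\le\Lambda/g$ for such pairs.

At a time $t_1=C\log g$, w.o.p.\ each lead has at most $\log^2g$ leads of $\cC_{t_1}$ within distance $2n\rho$. So \eqref{eq:sharp} holds with $\kappa_1=\Lambda/g$. Survivors are at least $K/2$ apart. Hence by \eqref{eq:mom}, at time $t_1+2\log g$ they satisfy $P_{xy}\le1/g$, except with probability $K^{-100}$. The last part of Lemma \ref{lem:order} gives $P_{xy}\le\Lambda/g$ at the end.

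\step5 (R3) holds.

\medskip
Let $\cE'$ be the final form, $u$ a function on $A'$, and $\hat u$ its average at the new level. Tile the plane by squares $Q$ of side $\xi$. Put $\cV_Q:=\min_c\sum_{x\in A'\cap9Q}(u_x-c)^2$, and let $\cV_U$ be the sum over the tiles meeting $U$.

Given a square $U$, close first only the non-survivors in $U^-$, and call the resulting form $\cE^1$. Let $u^*$ be $u$ on $A'\cap U^-$ and $\hat u$ on the leads outside $U^-$. Rows of leads farther than $2\xi$ inside $U$ change negligibly afterwards, w.o.p. For the others we use \eqref{eq:range} and \eqref{eq:second}. This gives
\begin{equation}\label{eq:upper}
\cE^1_{U^+}(u^*)\le\cE'_U(u)+\Lambda\cV_{\rm rim},
\end{equation}
where the rim is the $20\xi$-neighborhood of the boundary of $U$.

Extend $u^*$ to the closed leads in reverse order, by the minimizing values in Lemma \ref{lem:basic}(b), and call the result $\tilde u$. The vectors $\phi^w$ are w.o.p.\ negligible outside $U$, by (A1) and Lemma \ref{lem:basic}(a). Therefore
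\begin{equation}\label{eq:local}
\cE^1_{U^+}(u^*)=\cE^0_{U^+}(\tilde u)+M(\tilde u^{\rm ext}),\qquad|M(\tilde u^{\rm ext})|\le\epsilon\,\cE^0_{U^+}(\tilde u),
\end{equation}
by \eqref{eq:ext}. In \eqref{eq:upper} and \eqref{eq:local} we have omitted negligible multiples of the squared oscillation of $u$ on $U$ and its rim.

A tile contains $\Lambda g$ survivors. Apply \eqref{eq:osc} to $\tilde u$ on single cells and to its smoothing on $9Q$. This gives $\cV_Q\le\Lambda\cE^0_{10Q}(\tilde u)$ for tiles inside $U$ and away from the rim. Hence
\[
\cV_U\le\Lambda\big(\cE'_U(u)+\cV_{\rm rim}\big).
\]
Use this for concentric squares between $B(z,RK)$ and $B(z,2RK)$ whose radii increase by $100\xi$. There are $\Omega/\Lambda$ of them, and the usual hole-filling iteration yields
\[
\cV_{B(z,RK)}\le\Lambda\cE'_{B(z,3RK)}(u)+K^{-10}\osc_{B(z,3RK)}(u)^2 .
\]
We may truncate $u$ to its range on $B(z,RK)$. The last term is then absorbed on the left. Passing from overlapping tiles to the whole square costs a factor $C\Omega^2$, which proves (R3). All our bounds have room to spare, so by Lemma \ref{lem:screen} they also hold when $S$ is computed in the smaller square.

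\step6 The bound on $\nu_i$.

\medskip
Take $U=B(z,LK/2)$ in Step 5. Let $\Phi(\tilde u)$ be the integral over $U$ of the $i$-th derivative of the smoothing (A3) of $\tilde u$. It involves only values near the boundary of $U$, where $\tilde u=\hat u$. By (R3), therefore,
\[
\Big(\Phi(\tilde u)-\int_U\partial_i\hat u\Big)^2\le g^C\cE'_{\partial U}(u),\qquad\Lambda\cV_{\rm rim}\le\Omega^C\cE'_{\partial U}(u).
\]
Let $f$ maximize $\Phi^2/\cE^0_{U^+}$, with $\cE^0_{U^+}(f)=1$. Expanding the inverse of the form in \eqref{eq:local}, and using \eqref{eq:upper}, we obtain
\[
\nu_i(z)\le\nu_i^*(z)\big(1-M(f^{\rm ext})+2\epsilon^2\big)+g^C/K
\]
on the events used above. The martingale $M(f^{\rm ext})$, stopped at a violation of \eqref{eq:order}, is bounded and has mean zero. The factor $2$ is absorbed by the slack in the choice of $\epsilon$.\qed

\section*{Appendix C: Proof of Theorem \ref{thm:repair}}

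Cover the regular region by overlapping squares $B(z,R)$, each holding about $\Omega^2g$ leads, and let $u_B$ be the mean of $u$ on $B$. By (R3),
\[
\sum_B\sum_{x\in B}(u_x-u_B)^2+g\sum_{B\sim B'}(u_B-u_{B'})^2\le\Omega^C\cE(u).
\]
Effective resistances are logarithmic in a planar grid, also when a square is removed. So \eqref{eq:nash} holds for $\mu$ supported outside any square containing $F_0$, and it uses only edges near that exterior. If $F_0$ misses $B(z_0,52LK)$, nothing needs to be closed and we go to Step 3.

\step1 Closing the irregular region.

\medskip
Let $F$ be the set of leads in $F_0$, so that $|F|\le g^{11}$. We keep $F$ open and close the leads around it in successive square layers of width $L$. Put
\[
Y:=1+m-S_{FF}S_{FF}^*,\qquad\Psi:=\log\det Y,\qquad\lambda_x:=S_{Fx}^*Y^{-1}S_{Fx}.
\]
Up to a constant, $\det Y$ is the determinant of the Hermitian block matrix with diagonal blocks $\sqrt{1+m}$ and off-diagonal blocks $S_{FF}$, $S_{FF}^*$. Closing $w\notin F$ is a perturbation of rank two. It multiplies $\det Y$ by $|1+\alpha\zeta|^2-(1+m)|\zeta|^2\lambda_w^2/T_w^2$, for some $\alpha$ that does not depend on $\theta$. This is positive for $|\theta|\le1$. So $\zeta/(1+\alpha\zeta)$ is holomorphic in $\theta$, with derivative $T_w$ at $0$, and $\E\log|1+\alpha\zeta|=0$. It follows that
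\[
\E[\Psi'-\Psi]\le-\lambda_w^2 .
\]
If the next layer contains a lead with $\lambda_w>g^{-2}$, we close that lead first and then the rest of the layer. Otherwise we stop. Since $\Psi$ ranges over an interval of length $2|F|\log^2g$, the expected number of further layers is always at most $\Lambda g^{15}$. So w.o.p.\ we stop within $g^{16}$ layers. Then $\lambda_x\le g^{-2}$ for all $x\notin F$, because beyond the next layer this follows from Lemma \ref{lem:screen}.

The closed set, which we call the moat, is one of $g^{16}$ fixed sets. Lemma \ref{lem:order} applies to each of them, with $D$ the set of leads in $B(z_0,55LK)\setminus F_0$. So w.o.p.\ its conclusions hold for the moat.

Now close $F$, or $F\setminus\{o\}$. In the latter case put $\theta_o=0$. By \eqref{eq:close}, the row of $x\notin F$ changes by $S_{xF}\mathcal K$, where $\mathcal K$ is a matrix with $\|S_{F^cF}\mathcal K\|\le2$. By Lemma \ref{lem:basic}(d), w.o.p.\ $\|\mathcal K\|^2\le1/m$. As $\overline Y=m+S_{F^cF}^*S_{F^cF}$, we get
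\begin{equation}\label{eq:rows}
\|S_{xF}\mathcal K\|^2\le\lambda_x\big(4+m\|\mathcal K\|^2\big)\le5g^{-2}.
\end{equation}
This includes the new entry $S_{xo}$. Together with Lemmas \ref{lem:screen} and \ref{lem:order}, it proves (A1).

\step2 (A2) holds.

\medskip
Let $\Gamma$ consist of the leads within distance $10R$ of the moat, together with $o$. By (R2) and Lemma \ref{lem:basic}(a), rows of leads farther than $R$ from the moat have w.o.p.\ changed only negligibly. So \eqref{eq:nash} still holds for $\mu$ supported outside $\Gamma$.

For $\varphi$ supported in $\Gamma$ we claim that $\|\varphi\|^2\le\Omega^C\cE(\varphi)$. Before $F$ is closed, and with $\varphi_o=0$, this follows from \eqref{eq:schur} and (R3). By \eqref{eq:rows}, closing $F$ changes the matrix of $\cE$ on $\Gamma$ by $O(1/g)$ in norm, apart from its diagonal entry $T_o\ge v^2$. This proves the claim.

For general $\mu$, sweep its part on $\Gamma$ out of $\Gamma$ by the walk. Then $X(\mu)$ is at most $\Omega^C\|\mu\|_2^2$ plus the value of $X$ on the swept measure. Sweeping does not increase the $\ell^1$-norm. By the claim it multiplies the $\ell^2$-norm by at most $\Omega^C$. This proves (A2).

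\step3 (A3) and (A4) hold.

\medskip
Let $F_1$ be the square of radius $g^{22}$ concentric with $F_0$. Write $u$ on $\Gamma$ as its harmonic extension from outside plus a remainder, and use the claim in Step 2. With (R3), this gives $\osc_{F_1}(u)^2\le g^{50}\cE_{2F_1}(u)$, as well as the second bound in (A3).

In the empty cells assign to $u$ the value it has at a fixed lead of $F_1$. Let $\bar u$ be $\hat u$ averaged first over squares of radius $L/2$ and then over squares of radius $\rho$. Let $\omega$ be a probability density carried by regular points whose surroundings are unchanged, and write $U_z=B(z,L/2)$. By \eqref{eq:nu} and the Cauchy--Schwarz inequality,
\[
\Big(\int\omega(z)\,L^{-2}\!\int_{U_z}\partial_i\hat u\;dz\Big)^2\le\Big(\int\omega\,\nu_i\Big)\,\|\omega\|_\infty\,\Big(1+\frac2g\Big)\,\cE_{W'}(u).
\]
Here $W'$ is the $L$-neighborhood of the support of $\omega$. Indeed, an edge lies in $U_z$ for a set of $z$ of measure at most $L^2$, and in $\partial U_z$ for a set of measure at most $CRL\le L^2/g^2$. This gives the first bound in (A3) and the statement about $\nu_i^*$. The hypothesis on $q$ gives (A4). In both, $F_1$ contributes a lower order term, since $\rho=g^{100}$.\qed

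\section*{Appendix D: Proof of Theorem \ref{thm:start}}

We move only the leads in $B(z_0,51LK)$ and keep the others fresh. The screening proved below then transfers the result to the actual state. With $d=|x-y|$, put
\[
b(x,y)^2:=(1+d)^{-1}\exp\big(-\sqrt{d/(g\log g)}\,\big),
\]
and let $b_1$ be defined with half this exponent. Then
\begin{equation}\label{eq:b}
b(x,w)\,b(w,y)\le C\,b(x,y)\big(b_1(x,w)+b_1(w,y)\big),\qquad\sum_wb_1(x,w)^2\le Cg\log g .
\end{equation}
Let $G^{\rm f}$ be the Green's function of the fresh state. On the scale considered, $\gamma$ is constant up to a negligible error. For $E\in J$ the curve $-2\cos k_1-2\cos k_2=E$ is smooth and has non-vanishing curvature. The classical stationary phase asymptotics of the free Green's function, in which one critical point contributes, and the Combes--Thomas estimate give
\begin{equation}\label{eq:free}
|G^{\rm f}_{xy}|\le Cb(x,y),\qquad|G^{\rm f}_{xy}|\ge c\,b(x,y)\quad\text{for }C\le|x-y|\le10g .
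\end{equation}
For bounded $x-y$, $\im G^{\rm f}_{xy}$ is within $o(1)$ of the Fourier transform of a positive density on this curve. In particular $\im G^{\rm f}_{xx}\asymp1$.

\step1 After the motions are stopped at the edges of the strip, w.o.p.\ $|G_{xy}-G^{\rm f}_{xy}|\le o(1)\,b(x,y)$.

\medskip
Move the sites one by one, as long as this bound holds. The displacement $a$ of $Z_w$ has $\E|a|^2\le2\gamma v$ and $\PP(|a|>nv)\le C(\gamma/v)e^{-n}$. The increment of the martingale $G_{xy}$ is $-a(1+aG_{ww})^{-1}G_{xw}G_{wy}$. Its first factor is at most $C\min\{|a|,1\}$, because $\im G_{ww}\ge c$. By \eqref{eq:b} and Freedman's inequality, w.o.p.\ the total change is at most $C\sqrt v\log^2g\;b(x,y)$.

\step2 The same bound persists when the clusters are closed, for $x,y$ farther than $g^{1/10}/4$ from all closed clusters.

\medskip
After Step 1, each site is a lead independently with probability $\gamma/v$. A \emph{cluster} is a component with at least two leads, when leads within distance $g^{1/10}$ are joined. With probability $1-K^{-100}$, all clusters have at most $k_0=k_0(C_1)$ elements. W.o.p.\ a square of side $d$ meets at most $\Lambda(1+d^2g^{-9/5})$ of them. So the sum of $b_1(x,F)$ over the clusters $F$ farther than $g^{1/10}/4$ from $x$ is at most $\Lambda g^{-1/20}$. By \eqref{eq:b}, it suffices to show that closing one cluster $F$, with arbitrary real values, changes $G_{xy}$ by at most $Cb(x,F)b(F,y)$.

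First set $Z=0$ on $F$. This is a small perturbation, after which the potential near $F$ is real and bounded. Inserting real values on $F$ changes $G_{xy}$ by $-G_{xF}\,t\,G_{Fy}$, where $\|Y^{1/2}tY^{1/2}\|\le1$ for $Y=\im G_{FF}$. So we need
\begin{equation}\label{eq:cluster}
|(Gf)(x)|^2\le Cb(x,F)^2\,\|\eta^{1/2}Gf\|^2\qquad\text{for $f$ supported in $F$.}
\end{equation}
Neither side changes if we add $(\Delta+Z-E)\varphi$ to $f$, with $\varphi$ supported near $F$.

Choose constants $d_1\ll d_2\ll\dots\ll d_{k_0+1}$. For some $i$, the set $F$ splits into groups of diameter at most $k_0d_i$ that are $d_{i+1}$-separated. Eliminating one row after another, we may assume that near each group $f$ lives on two adjacent rows of length $Cd_i$. The Fourier transform of such a piece is, up to a phase, $p_0(k_1)+p_1(k_1)e^{ik_2}$. It cannot vanish on the curve, which is symmetric under $k_2\mapsto-k_2$, unless the piece is zero. So $\im G\ge c(d_i)$ on these pieces. Different groups interact by at most $C(d_i)d_{i+1}^{-1/2}$. Hence $\|\eta^{1/2}Gf\|^2=\langle f,\im G\,f\rangle\ge c\|f\|^2$, and \eqref{eq:cluster} follows.

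\step3 The state is admissible.

\medskip
The remaining leads are $g^{1/10}$-separated. W.o.p.\ they obey the count in (A0), and each square of side $g$ contains between $cg/v$ and $Cg/v$ of them. By Step 2 and \eqref{eq:free}, $T_x\asymp v$ and $P_{xy}\le Cb(x,y)^2$. Moreover $P_{xy}\ge cv^2/g$ for $|x-y|\le10g$.

The upper bound gives (A0), (A4) and the tail bound in (A1). It also gives screening at distance $g^6$. For sites near a closed cluster, cut the wave off at distance $g^{1/10}/3$ from the cluster and use $\|G\|\le e^{5g}$. The lower bound gives $\min_c\sum_{x\in B}(u_x-c)^2\le\Lambda\cE_B(u)$ on squares $B$ of radius $5g$. This implies (A2) with $\Theta=\Lambda$, as at the beginning of Appendix C. It implies (A3) if we let $\bar u$ be a smooth average of $u$ on the scale $g$, averaged once more over squares of radius $\rho$.\qed

\end{document}
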